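\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title[Irreducibility on character varieties]{Irreducibility of mapping class group representations on $\SU(2)$ character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decompose the unitary representation of the mapping class group of a closed surface of genus at least two on $L^2$ of its $\SU(2)$ character variety. This representation is the large level limit of the action of the mapping class group on TQFT curve operators. It has exactly three irreducible summands, one of which consists of the constants. This solves the $\SU(2)$ case of a problem of W. Goldman.
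\end{abstract}

\maketitle

\section{Introduction}

At each level, the Witten--Reshetikhin--Turaev TQFT provides a finite dimensional projective representation of the mapping class group, and a basic problem is to split it into irreducible pieces. As the level tends to infinity, endomorphisms of the TQFT space turn into functions on the $\SU(2)$ character variety, and the same problem arises for the resulting unitary representation. Goldman's ergodicity theorem identifies its invariant vectors, and Goldman asked for its entire decomposition~\cite{G06}. We find this decomposition for every closed surface of genus at least two.

\subsection{Statement of the main result}

Fix a closed oriented surface $S$ of genus $g\geq 2$. Let
\[X=\Hom(\pi_1(S),\SU(2))/\SU(2),\]
and let $\mu$ be the symplectic volume on $X$, normalized to have mass one. The mapping class group $\Mod(S)$ preserves $\mu$. So does the finite group $A=\Hom(\pi_1(S),\{\pm1\})$, which acts by multiplication and is normalized by $\Mod(S)$. This gives a $\Mod(S)$--invariant decomposition
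\[L^2(X)=\C\oplus L^2_+\oplus L^2_-.\]
Here $L^2_+$ consists of the $A$--invariant functions of mean zero, and $L^2_-$ is the orthogonal complement of all $A$--invariant functions. The quotient $X/A$ is the component of the $\SO(3)$ character variety which contains the trivial representation.

\begin{thm}\label{thm:main}
The representations of $\Mod(S)$ on $\C$, $L^2_+$ and $L^2_-$ are irreducible and pairwise inequivalent.
\end{thm}

Write $\tr_\gamma$ for the trace function of a curve $\gamma$. The main step of the proof shows that the functions $1$, $\tr_\gamma$ and $\tr_\gamma^2$, with $\gamma$ simple and nonseparating, span a dense subspace of $L^2(X)$. By contrast, their algebraic span misses most polynomial functions, since multicurves are linearly independent.

The summand $L^2_+$ remains irreducible under much smaller groups.

\begin{thm}\label{thm:subgroup}
Any subgroup of $\Mod(S)$ which contains a nonzero power of each Dehn twist acts irreducibly on $L^2_+$. In particular, this holds for all finite index subgroups.
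\end{thm}

Theorem~\ref{thm:main} also determines all self-joinings and all factors of the action. For $a\in A$, let $\mu_a$ be the image of $\mu$ under $\rho\mapsto(\rho,a\rho)$.

\begin{cor}\label{cor:joinings}
Every $\Mod(S)$--invariant probability measure on $X\times X$ with both marginals equal to $\mu$ is a convex combination of
\[\mu\times\mu,\qquad \mu_1,\qquad \frac{1}{4^g-1}\sum_{a\neq 1}\mu_a.\]
The only measurable factors of the action of $\Mod(S)$ on $(X,\mu)$ are $X$, $X/A$ and a point.
\end{cor}

\subsection{Notes}

Roberts~\cite{Roberts} used commuting Dehn twists to show that the TQFT space $V_p$ of a closed surface is irreducible when $p/2$ is prime. Koberda and Santharoubane~\cite{KS} obtained irreducibility at all levels in the presence of a point colored by $1$. Other cases, irreducible and reducible, appear in~\cite{AF,Korinman,KM}.

Curve operators span $\End(V_p)$, and at the standard unitary root of unity their normalized traces converge to integrals over $X$~\cite{MN}. In this sense $L^2(X)$ is the limit of $\End(V_p)$ with its conjugation action. Irreducibility of $V_p$ says that $\End(V_p)$ has no invariant vectors besides the scalars, and its counterpart in the limit is Goldman's ergodicity theorem~\cite{G97}. Irreducibility of the traceless part of $\End(V_p)$ is stronger. For the $\SO(3)$ theory at prime levels, it follows from the density theorem of Larsen and Wang~\cite{LW}; see also~\cite{DGS}. Our theorems are the counterpart of this stronger statement. Irreducibility does not pass to limits of representations, and our proofs do not use TQFT.

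The closest earlier results on $L^2(X)$ concern its finite dimensional subrepresentations. The action is ergodic and weakly mixing~\cite{G97,PX}, and the Johnson kernel already acts ergodically~\cite{FuM}. We know of no earlier description of an infinite dimensional irreducible summand.

We rely on Goldman's description of Dehn twists as rotations along circles. Roberts' argument is not available, because the joint spectrum of commuting twists on $L^2(X)$ has infinite multiplicity. Our substitute is the identity
\[D_\delta\tr_\gamma+D_\delta^{-1}\tr_\gamma=\tr_\delta\tr_\gamma,\]
where $\gamma$ and $\delta$ meet once and $D_\delta$ is the Dehn twist. It is a classical analogue of the skein relation by which~\cite{KS} writes a curve operator in terms of two mapping classes. It implies that suitable truncations of $\tr_\gamma$ have a gap in their $D_\delta$--spectrum, and any intertwining operator preserves such a gap. We show that a function of $\tr_\gamma$ with a gap must be a polynomial. The recursion on Fourier modes used for this is in the style of Guillemin and Kazhdan~\cite{GK}.

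Goldman posed his problem for general compact groups, and we do not settle it in higher rank. The proof uses the fact, special to $\SU(2)$, that multicurves span the polynomial functions on $X$.

\section{Background}

This section collects standard facts from~\cite{G86,G97,JW}. Equalities of measurable functions are understood almost everywhere.

\subsection{Pants decompositions}

For a simple closed curve $\gamma$, write $\tr_\gamma=2\cos\theta_\gamma$ with $\theta_\gamma\in[0,\pi]$. We use $D_\gamma$ both for the Dehn twist and for its action on $L^2(X)$. For a set $\Lambda$ of disjoint, pairwise non-isotopic essential curves, let $\theta_\Lambda=(\theta_\gamma)_{\gamma\in\Lambda}$, and let $H_\Lambda\subset L^2(X)$ be the space of functions of $\theta_\Lambda$. As $\Gamma$ ranges over pants decompositions, the spaces $H_\Gamma$ span a dense subspace of $L^2(X)$, by the trace identity and the Stone--Weierstrass theorem.

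Let $\Gamma$ be a pants decomposition. The map $\theta_\Gamma$ sends $\mu$ to normalized Lebesgue measure on the convex polytope defined by the inequalities
\begin{equation}\label{eq:pants}
|\theta_1-\theta_2|\leq\theta_3\leq\min(\theta_1+\theta_2,\,2\pi-\theta_1-\theta_2),
\end{equation}
one for each pair of pants with boundary angles $\theta_1,\theta_2,\theta_3$. The generic fibers of $\theta_\Gamma$ are the orbits of the twist flows along $\Gamma$. For any $m\neq0$, the functions fixed by $D_\gamma^m$ are exactly those invariant under the twist flow of $\gamma$. Hence $H_\Gamma$ is the common fixed space of any nonzero powers of the twists about $\Gamma$.

Convexity of the polytope has the following consequence, which we use without further comment: if $\Lambda,\Lambda'\subset\Gamma$, then a function of $\theta_\Lambda$ which is also a function of $\theta_{\Lambda'}$ is a function of $\theta_{\Lambda\cap\Lambda'}$.

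Let $Z$ be a connected union of pairs of pants. The volume of its polytope of interior angles, for given boundary angles $s_1,\dots,s_r$, is a constant multiple of
\begin{equation}\label{eq:witten}
V_Z(s_1,\dots,s_r)=\sum_{n\geq1}n^{\chi(Z)}\sin(ns_1)\cdots\sin(ns_r).
\end{equation}
This is Witten's formula~\cite{Witten}. For one pair of pants it is the Fourier expansion of the indicator function of~\eqref{eq:pants}, and the general case follows by orthogonality.

\subsection{Elementary moves}\label{ss:moves}

Write $\Gamma=\Gamma'\cup\{\delta\}$, and let $Y$ be the component of $S\setminus\Gamma'$ containing $\delta$. It is a one--holed torus or a four--holed sphere. Let $\gamma\subset Y$ meet $\delta$ once in the first case and twice in the second. Replacing $\delta$ by $\gamma$ is an \emph{elementary move}, and such moves connect any two pants decompositions~\cite{HT}. We write $\Mod(Y)$ for the group generated by the twists about curves in $Y$.

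The functions fixed by the twists about $\Gamma'$ form a direct integral of spaces $L^2(X_b)$ over the values $b$ of $\theta_{\Gamma'}$. Here $X_b$ is the character variety of $Y$ with the boundary traces prescribed by $b$, and $\Mod(Y)$ acts on each fiber $X_b$. Put $x=\tr_\delta$ and $y=\tr_\gamma$. Off a null set, $X_b$ has coordinates $(\theta,t)\in I\times\R/2\pi\Z$, where $\theta=\theta_\delta$ and $I$ is an open interval. In these coordinates the measure is a multiple of $d\theta\,dt$, and
\[y=\alpha(\theta)+\beta(\theta)\cos t,\qquad D_\delta\colon(\theta,t)\mapsto(\theta,t+\varphi(\theta)).\]
We have $\varphi=\theta$ for the torus and $\varphi=2\theta$ for the sphere. The functions $\alpha$ and $\beta^2$ are real analytic on $(0,\pi)$, and $\beta>0$ on $I$. The function $\beta$ vanishes at each endpoint of $I$ lying in $(0,\pi)$. For almost every $b$ there is such an endpoint, and we discard the other values of $b$.

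We expand functions on $X_b$ as $f=\sum_kf_k(\theta)e^{ikt}$. For a bounded Borel function $\psi$ on the circle,
\begin{equation}\label{eq:spectral}
(\psi(D_\delta)f)_k=\psi(e^{ik\varphi})f_k.
\end{equation}
The roles of $\gamma$ and $\delta$ are symmetric. In particular, the functions on $X_b$ fixed by $D_\gamma$ are the functions of $y$.

\subsection{The one--holed torus}\label{ss:torus}

If $Y$ is a torus with boundary $c$, then
\[I=\Big(\frac{\theta_c}{2},\,\pi-\frac{\theta_c}{2}\Big),\qquad\alpha=0,\qquad\beta^2=4\Big(1-\frac{\sin^2(\theta_c/2)}{\sin^2\theta}\Big).\]
The group $A_Y=H^1(Y;\Z/2)$ acts on each fiber by changing the signs of $x$ and $y$, and is normalized by $\Mod(Y)$. There is an orthogonal decomposition
\[H_{\Gamma'\cup\{\gamma\}}=H_{\Gamma'}\oplus K_1\oplus K_2.\]
Here $K_1$ consists of the functions which are odd in $y$, and $K_2$ consists of those which are even in $y$ and have mean zero on each fiber. We put
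\[p_1=y\in K_1,\qquad p_2=y^2-m(\theta_c)\in K_2,\]
where $m(\theta_c)$ is the mean of $y^2$ on the fiber.

\subsection{The four--holed sphere}\label{ss:sphere}

Suppose that $Y$ is a sphere with boundary traces $a_1,\dots,a_4$, and that $\delta$ separates the first two boundary components from the last two. Let $z$ be the trace of a third curve meeting each of $\gamma$ and $\delta$ twice. Then
\[x^2+y^2+z^2+xyz=A_xx+A_yy+A_zz+A_0,\]
where the coefficients are constant on $X_b$ and $A_y+A_z=(a_1+a_2)(a_3+a_4)$. This last quantity is nonzero for almost every $b$. Taking the discriminant in $z$ gives
\begin{equation}\label{eq:alpha}
\alpha=\frac{2A_y-A_zx}{4-x^2},\qquad\alpha^2-\beta^2=-\frac{A_z^2-4x^2+4A_xx+4A_0}{4-x^2}.
\end{equation}
The curves meeting $\delta$ twice have traces $y_n$, $n\in\Z$, with $y_0=y$ and $y_1=z$. The twist $D_\delta$ shifts $n$ by two, and
\begin{equation}\label{eq:skein}
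xy_n+y_{n+1}+y_{n-1}\ \text{ is constant on }X_b.
\end{equation}

By~\eqref{eq:pants}, the closure of $I$ lies in $(0,\pi)$ for almost every $b$, unless the two boundary components on each side of $\delta$ are glued to each other in $S$. This exception can occur for at most one of the three curves with traces $x$, $y$, $z$.

\section{Proof of Theorem~\ref{thm:main}}

We call a bounded self-adjoint operator on $L^2(X)$ an \emph{intertwiner} if it commutes with $\Mod(S)$. Let $\E$ be the closed span of $1$ and of all $\tr_\gamma$ and $\tr^2_\gamma$ with $\gamma$ simple and nonseparating. The orthogonal projection $P$ onto $\E$ is an intertwiner. We will show that $\tr_\gamma$ and $\tr_\gamma^2-\int\tr_\gamma^2d\mu$ are eigenvectors of every intertwiner, and that $P=1$.

\begin{prop}\label{prop:multi}
A bounded operator which commutes with a nonzero power of each Dehn twist preserves every $H_\Lambda$.
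\end{prop}

\begin{proof}
Such an operator preserves $H_\Gamma$ for every pants decomposition $\Gamma$. In the notation of Subsection~\ref{ss:moves}, a function of $y$ on $X_b$ which does not depend on $t$ is constant. Hence $H_{\Gamma'}=H_{\Gamma'\cup\{\delta\}}\cap H_{\Gamma'\cup\{\gamma\}}$ is preserved as well. Finally, for $\Lambda\subset\Gamma$, the space $H_\Lambda$ is the intersection of the spaces $H_{\Gamma\setminus\{\delta\}}$ over $\delta\in\Gamma\setminus\Lambda$.
\end{proof}

The next proposition is the analytic core of the proof. It applies to both kinds of subsurface.

\begin{prop}\label{prop:gap}
Let $f=F(y)\in L^2(X_b)$.
\begin{enumerate}
\item If $\one_J(D_\delta)f=0$ for some nonempty open arc $J$ of the circle, then $F$ is a polynomial.
\item If $f_k=f_{k+1}=0$ for some $k\geq0$, then $F$ is a polynomial of degree less than $k$. For $k=0$, this means that $F=0$.
\end{enumerate}
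\end{prop}

\begin{proof}
The vector field $(\alpha'+\beta'\cos t)\,\partial_t+\beta\sin t\,\partial_\theta$ annihilates $y$. Approximating $F$ by smooth functions, we see that it annihilates $f$ as a distribution. In terms of Fourier coefficients, this reads
\begin{equation}\label{eq:rec}
\beta\,(f'_{j+1}-f'_{j-1})+\beta'\big((j+1)f_{j+1}+(j-1)f_{j-1}\big)+2j\alpha'f_j=0
\end{equation}
for all $j\in\Z$. Note also that $f_{-j}=f_j$. If $f(\theta,\cdot)$ is a trigonometric polynomial, then $F$ agrees with a polynomial of the same degree on the interval
\[U_\theta=\big(\alpha(\theta)-\beta(\theta),\,\alpha(\theta)+\beta(\theta)\big).\]
As $\theta$ ranges over any dense subset of $I$, these intervals cover the connected set $\bigcup_{\theta\in I}U_\theta$. So if $F$ is a polynomial on $U_\theta$ for a dense set of $\theta$, then $F$ is a polynomial.

(1) By~\eqref{eq:spectral}, $f_j$ vanishes wherever $e^{ij\varphi}\in J$. Choose $\theta_0\in I$ with $\varphi(\theta_0)/\pi$ irrational. There are positive integers $k<l$ of opposite parity such that $e^{ik\varphi(\theta_0)}$ and $e^{il\varphi(\theta_0)}$ lie in $J$. Then $f_k=f_l=0$ on an open interval $I_0$ containing $\theta_0$.

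On $I_0$, the equations~\eqref{eq:rec} with $k<j<l$ form a closed linear system for the functions $f_{k+1},\dots,f_{l-1}$. The matrix multiplying the derivatives is $\beta$ times a tridiagonal matrix with $1$ above the diagonal, $0$ on it and $-1$ below it. Its size $l-k-1$ is even, so it is invertible. The coefficients of the system are analytic, and therefore $f_k,\dots,f_l$ are analytic on $I_0$. For $j\geq l$, equation~\eqref{eq:rec} is an inhomogeneous linear differential equation for $f_{j+1}$. By induction, all $f_j$ with $j\geq k$ are analytic on $I_0$.

For all large $j$, we have $e^{ij\varphi}\in J$ on some open subinterval of $I_0$, so $f_j=0$ on $I_0$. Thus $F$ is a polynomial on $U_\theta$ for almost every $\theta\in I_0$. The possible $\theta_0$ are dense in $I$, so $F$ is a polynomial.

(2) Equation~\eqref{eq:rec} with $j=k+1$ shows that $f_{k+2}$ is a constant multiple of $\beta^{-(k+2)}$. The analytic function $\beta^2$ vanishes at an endpoint of $I$, so $\beta^{-(k+2)}$ is not square integrable. Hence $f_{k+2}=0$. By induction, $f_j=0$ for all $j\geq k$.
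\end{proof}

In the next two propositions, $Y$ is a one--holed torus and we use the notation of Subsection~\ref{ss:torus}.

\begin{prop}\label{prop:cyclic}
Let $j\in\{1,2\}$, and let $f$ be a bounded function of $\theta_{\Gamma'}$. Suppose that a closed $\Mod(Y)$--invariant subspace of $L^2(X)$ contains $G(\theta_c)fp_j$ for every bounded $G$. Then it contains $fh$ for every bounded $h\in K_j$ which depends only on $\theta_c$ and $y$.
\end{prop}

\begin{proof}
It suffices to show that on each fiber, $h$ lies in the closed span $W$ of the $\Mod(Y)$--orbit of $p_j$. Indeed, let $v$ be orthogonal to the given subspace, and project $\bar fv$ onto the functions of the restriction to $Y$. On almost every fiber the result is orthogonal to $W$, hence to $h$. So $v$ is orthogonal to $fh$.

Let $u$ be the component of $h$ orthogonal to $W$. It is fixed by $D_\gamma$, so it is a function of $y$. It is orthogonal to $\psi(D_\delta)p_j$ for all $\psi$.

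Suppose that $j=1$. Both $h$ and $W$ are orthogonal to the $A_Y$--invariant functions, so $u$ is odd in $y$. Thus $u_2=0$. If $\psi$ is supported in the upper half circle, then $\psi(D_\delta)y=\frac12\beta\,\psi(e^{i\theta})e^{it}$. Hence $u_1=0$, and Proposition~\ref{prop:gap}(2) gives $u=0$.

Suppose that $j=2$. Both $h$ and the elements of $W$ are $A_Y$--invariant with mean zero, so $u$ is even in $y$ with mean zero. Thus $u_3=0$. The functions $\beta$ and $u_2=u_{-2}$ are invariant under $\theta\mapsto\pi-\theta$. So for $\psi(1)=0$, orthogonality to $\psi(D_\delta)p_2$ reads
\[\int_I\beta^2u_2\,\overline{\psi(e^{2i\theta})}\,d\theta=0.\]
Hence $u_2=0$. By Proposition~\ref{prop:gap}(2), $u$ has degree at most one, and so $u=0$.
\end{proof}

\begin{prop}\label{prop:local}
Let $T$ be an intertwiner and let $j\in\{1,2\}$.
\begin{enumerate}
\item The operator $T$ preserves $K_j$. On $K_j$, it commutes with multiplication by bounded functions of $\theta_c$.
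\item If $f$ is a bounded function of $\theta_{\Gamma'}$, then $T(fp_j)=\tilde fp_j$ for some function $\tilde f$ of $\theta_{\Gamma'}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:multi}, $T$ preserves $K=K_1\oplus K_2$. For $0<s<\pi$, let $K_j(s)$ consist of the elements of $K_j$ supported where $\theta_c\geq s$.

Let $N_1(s)$ be the space of $v\in K$ whose spectral measure for $D_\delta$ is supported on
\[\{1\}\cup\{e^{\pm i\theta}: s/2\leq\theta\leq\pi-s/2\}.\]
This space is $T$--invariant. By~\eqref{eq:spectral}, it contains $fp_1$ whenever $f$ is supported where $\theta_c\geq s$. The even and odd parts of any $v\in N_1(s)$ involve different Fourier modes, so both lie in $N_1(s)$.

By Proposition~\ref{prop:gap}(1), an element $v$ of $N_1(s)$ is a polynomial in $y$ on almost every fiber. Where it is nonzero, its degree $d$ is positive, and $v_d$ is a nonzero multiple of $\beta^d$. The arc $\{e^{id\theta}:\theta\in I\}$ must then lie in one of the two arcs displayed above. Comparing midpoints and lengths, we find that
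\begin{equation}\label{eq:deg1}
d\text{ is odd}\qquad\text{and}\qquad d(\pi-\theta_c)\leq\pi-s.
\end{equation}
It follows that the even part of $v$ vanishes, and that $N_1(s)\subset K_1(s)$.

The closed span of the $\Mod(Y)$--orbit of $N_1(s)$ is $T$--invariant. It contains $K_1(s)$, by Proposition~\ref{prop:cyclic}. Its elements are supported where $\theta_c\geq s$, and they are orthogonal to $K_2$ because they have average zero under $A_Y$. So its intersection with $K$ is exactly $K_1(s)$, and $T$ preserves $K_1(s)$ for every $s$. Since $T$ is self-adjoint, this proves (1) for $j=1$ and shows that $T$ preserves $K_2$.

Now let $N_2(s)$ be the space of $v\in K_2$ whose spectral measure is supported on $\{1\}\cup\{e^{i\phi}:s\leq\phi\leq2\pi-s\}$. It is $T$--invariant, and it contains $fp_2$ whenever $f$ is supported where $\theta_c\geq s$. As before, its elements are polynomials on almost every fiber. Where they are nonzero, their degree satisfies
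\begin{equation}\label{eq:deg2}
d\geq2\text{ is even}\qquad\text{and}\qquad d(\pi-\theta_c)\leq2(\pi-s).
\end{equation}
So $N_2(s)\subset K_2(s)$, and the same argument proves (1) for $j=2$.

For (2), we may assume by linearity and continuity that $f$ is supported where $s\leq\theta_c<(s+\pi)/2$, for some $s$. By (1), $T(fp_j)$ is supported in the same region, and it lies in $N_j(s)$. Now \eqref{eq:deg1} and~\eqref{eq:deg2} force $d=j$. An element of $K_j$ of degree $j$ on a fiber is a multiple of $p_j$ there.
\end{proof}

Choose disjoint one--holed tori $Y_1,\dots,Y_g\subset S$, with boundary curves $c_i$ and nonseparating curves $\gamma_i\subset Y_i$. Complete these curves to a pants decomposition $\Gamma$. All curves of $\Gamma$ other than the $\gamma_i$ are separating, and $c_1$ is isotopic to $c_2$ when $g=2$. From here through Proposition~\ref{prop:tree}, we write $y_i=\tr_{\gamma_i}$.

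\begin{prop}\label{prop:scalar}
Let $T$ be an intertwiner.
\begin{enumerate}
\item For each nonempty $O\subset\{1,\dots,g\}$, the operator $T$ is scalar on the space of elements of $H_\Gamma$ which are odd in $y_i$ for $i\in O$ and even in the other $y_i$.
\item We have $Ty_1^2=\lambda y_1^2+\lambda'$ for some constants $\lambda$ and $\lambda'$. Moreover, $T$ acts by $\lambda$ on the elements of $H_\Gamma$ which are even in all $y_i$ and have mean zero on the fibers of $Y_1$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), relabel so that $1\in O$, and put $q=\prod_{i\in O}y_i$. In case (2), put $O=\{1\}$ and let $q$ be the function $p_2$ of the torus $Y_1$. Let $\Gamma_O=\Gamma\setminus\{\gamma_i:i\in O\}$. For $\Lambda\subset\Gamma_O$, let $M_\Lambda$ be the closure of the set of products $fq$, where $f$ is a bounded function of $\theta_\Lambda$.

\emph{Step 1: $T$ preserves $M_\Lambda$.} In case (1), Proposition~\ref{prop:multi} shows that $T(fq)/q$ is a function of $\theta_\Lambda$ and of the $y_i$ with $i\in O$. By Proposition~\ref{prop:local}(2), it does not depend on any of these $y_i$.

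In case (2), Propositions~\ref{prop:multi} and~\ref{prop:local} give
\[T(fq)=\tilde fq,\qquad T(fy_1^2)=\tilde fy_1^2+r,\]
where $\tilde f$ and $r$ are functions of $\theta_{\Gamma_O}$. But $T(fy_1^2)$ is a function of $\theta_\Lambda$ and $y_1$, and on each fiber $y_1$ ranges over an interval containing $0$. Comparing germs at $y_1=0$ shows that $\tilde f$ and $r$ depend only on $\theta_\Lambda$.

Taking $\Lambda=\emptyset$, we obtain $Tq=\lambda q$ for a constant $\lambda$. We also obtain the first assertion of (2).

\emph{Step 2: $T(fq)=\lambda fq$ for every bounded function $f$ of $\theta_{\Gamma_O}$ which is even in the $y_i$ with $i\notin O$.} Let $\Lambda_0=\{c_i:i\in O,\ i\neq1\}$. We prove the claim for functions of $\theta_\Lambda$, where $\Lambda_0\subset\Lambda\subset\Gamma_O$, by induction on $|\Lambda|$. For $\Lambda=\Lambda_0$, it follows from Proposition~\ref{prop:local}(1).

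Let $\Lambda\neq\Lambda_0$, and let $W$ be the component of $S\setminus\Lambda$ containing $\gamma_1$. The tori cut off by $\Lambda_0$ contain no further curves of $\Lambda$, so some curve $\eta\in\Lambda\setminus\Lambda_0$ is a boundary component of $W$. Let $s_1,\dots,s_r$ be the boundary angles of $W$, listed with multiplicity, and set
\[u=\prod_{l=1}^r2\cos s_l.\]
We claim that on $M_\Lambda$, the operator $T$ commutes with multiplication by $u$. If $c_1\in\Lambda$, then $u=\tr_{c_1}$ and this is Proposition~\ref{prop:local}(1).

Suppose that $c_1\notin\Lambda$, and let $G$ be a bounded function. By Proposition~\ref{prop:local}(1) and Step 1, $T$ commutes with the compression to $M_\Lambda$ of multiplication by $G(\theta_{c_1})$. This compression is multiplication by $\int G\,d\kappa$, where $\kappa$ is the conditional law of $\theta_{c_1}$ given $\theta_\Lambda$, with respect to the measure $q^2\mu$. Therefore $T$ commutes on $M_\Lambda$ with multiplication by every bounded Borel function of $\kappa$.

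The factors of $q$ coming from tori other than $Y_1$ are separated from $W$ by $\Lambda_0$, so they do not affect $\kappa$. Hence the density of $\kappa$ at $s$ is proportional to
\[w(s)\,V_{W\setminus Y_1}(s,s_1,\dots,s_r).\]
Here $w(s)>0$ is the integral of $p_1^2$ in case (1), or of $p_2^2$ in case (2), over the fiber of $Y_1$ with boundary angle $s$. By~\eqref{eq:witten},
\[\frac{\int w(s)^{-1}\sin(2s)\,d\kappa(s)}{\int w(s)^{-1}\sin(s)\,d\kappa(s)}=2^{\chi(W\setminus Y_1)}\,u.\]
So $u$ is a Borel function of $\kappa$, and the claim follows.

We have $u=\tr_\eta^eu'$, where $e=1$ if $\eta$ is separating and $e=2$ if $\eta$ is one of the $\gamma_i$. The factor $u'$ is a function of $\theta_{\Lambda\setminus\{\eta\}}$ which is nonzero almost everywhere. It is even in the $y_i$, since any $\gamma_i$ on the boundary of $W$ occurs there twice. By the inductive hypothesis and the claim, $T(u^kfq)=\lambda u^kfq$ for all $k\geq0$ and all bounded even functions $f$ of $\theta_{\Lambda\setminus\{\eta\}}$. The products $u^kf$ span a dense subspace of the even functions of $\theta_\Lambda$. This completes the induction.

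\emph{Step 3.} The $\lambda$--eigenspace of $T$ is closed and $\Mod(S)$--invariant. Starting from Step 2, apply Proposition~\ref{prop:cyclic} to each torus $Y_i$ with $i\in O$ in turn. We find that the eigenspace contains a dense subspace of the space in the statement.
\end{proof}

\begin{prop}\label{prop:tree}
For this pants decomposition, $H_\Gamma\subset\E$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:scalar} to $P$. Each of the spaces described there lies either in $\E$ or in $\E^\perp$. The space in (2) lies in $\E$, because $Py_1^2=y_1^2$.

For the space in (1), form a simple nonseparating curve $\eta$ as a band sum of the curves $\gamma_i$, $i\in O$. In $\pi_1(S)$, it is a product of conjugates of the $\gamma_i^{\pm1}$, one for each $i\in O$. When all these $y_i$ are close to $\pm2$, the function $\tr_\eta$ is therefore close to $2\prod_{i\in O}\operatorname{sign}(y_i)$. This happens on a set of positive measure, by~\eqref{eq:pants}. Thus $\tr_\eta$ has positive inner product with
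\[\prod_{i\in O}\operatorname{sign}(y_i)\,\one_{\{|y_i|>2-\epsilon\}}\]
for small $\epsilon>0$. So the space in (1) also lies in $\E$.

Let $N=H_\Gamma\cap\E^\perp$. Since $P$ preserves $H_\Gamma$, it suffices to show that $N=0$. Any of the tori can serve as $Y_1$, so the above shows that the elements of $N$ do not depend on any $y_i$. By Proposition~\ref{prop:multi}, $N$ is stable under the operation of averaging over one coordinate $\theta_\eta$ of the polytope, which is the orthogonal projection onto $H_{\Gamma\setminus\{\eta\}}$.

Let $\eta\in\Gamma$ be separating, and let $Z$ be the side of $\eta$ not containing $\gamma_1$. We show by induction on the genus of $Z$ that the elements of $N$ do not depend on $\theta_\eta$. We may assume that they do not depend on the angles interior to $Z$. Let $\theta_1$ and $\theta_2$ be the other two boundary angles of the pair of pants of $Z$ adjacent to $\eta$. If $Z$ is a torus, they are equal and take any value in $(0,\pi)$. Otherwise they take arbitrary independent values in $(0,\pi)$.

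Fix the angles outside $Z$. They confine $\theta_\eta$ to an interval $I'$. For $f\in N$, the average of $f$ over the intersection of $I'$ with the interval~\eqref{eq:pants} does not depend on $\theta_1$ and $\theta_2$. It is continuous in these variables, so we may put $\theta_1=\theta_2=s/2$. We see that the average of $f$ over $I'\cap(0,s)$ does not depend on $s$. Hence $f$ does not depend on $\theta_\eta$.

The elements of $N$ are thus constant. They are orthogonal to $1\in\E$, so $N=0$.
\end{proof}

It remains to pass from one pants decomposition to all the others.

\begin{prop}\label{prop:move}
Suppose that $\Gamma'\cup\{\delta\}$ and $\Gamma'\cup\{\gamma\}$ differ by an elementary move. If $H_{\Gamma'\cup\{\delta\}}\subset\E$, then $H_{\Gamma'\cup\{\gamma\}}\subset\E$.
\end{prop}

\begin{proof}
A move in a torus is realized by a mapping class, so we may assume that $Y$ is a four--holed sphere. We use the notation of Subsection~\ref{ss:sphere}. Let $W_b\subset L^2(X_b)$ be the closed span of the $\Mod(Y)$--orbit of $\C[x]$. An element of $H_{\Gamma'\cup\{\gamma\}}\cap\E^\perp$ is orthogonal to $W_b$ on almost every fiber. Since $P$ preserves $H_{\Gamma'\cup\{\gamma\}}$, it suffices to show that for almost every $b$, a function of $y$ orthogonal to $W_b$ is zero.

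We first show that $y\in W_b$. The component of $y$ orthogonal to $W_b$ is fixed by $D_\gamma$, so it has the form $F(y)$. Of the two curves with traces $x$ and $z$, at least one has its angle confined to a compact subinterval of $(0,\pi)$. Call this curve $\eta$. In the coordinates adapted to $\eta$, the function $y$ has only the modes $0$ and $\pm1$. By~\eqref{eq:spectral}, $\one_J(D_\eta)y=0$ for a small open arc $J$ with endpoint $1$. The projection onto $W_b$ commutes with $D_\eta$, so $\one_J(D_\eta)F(y)=0$ as well. By Proposition~\ref{prop:gap}(1), $F$ is a polynomial.

Return to the coordinates adapted to $\delta$. Since $F(y)$ is orthogonal to $\C[x]$, its average over $t$ vanishes. By~\eqref{eq:alpha}, the average of $y^d=(\alpha+\beta\cos t)^d$ is a rational function of $x$. At $x=-2$, the function $\alpha$ has a simple pole, because $A_y+A_z\neq0$, and $\beta^2/\alpha^2$ tends to $1$. The average of $y^d$ is therefore asymptotic to
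\[\alpha^d\cdot\frac1{2\pi}\int_0^{2\pi}(1+\cos t)^d\,dt\]
there, and has a pole of order exactly $d$. These averages are thus linearly independent, and $F=0$. So $y\in W_b$, and by symmetry $z\in W_b$.

It follows that all the $y_n$ lie in $W_b$. By~\eqref{eq:skein}, $W_b$ contains $\C[x]+\C[x]y$. If a function $f$ of $y$ is orthogonal to this space, then $f_0=0$ and $\alpha f_0+\beta f_1=0$. By Proposition~\ref{prop:gap}(2), $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:tree} and~\ref{prop:move}, $\E$ contains $H_\Gamma$ for every pants decomposition $\Gamma$. Hence $\E=L^2(X)$.

For $\gamma$ nonseparating, put $v_\gamma=\tr_\gamma^2-\int\tr^2_\gamma\,d\mu$. We have $\tr_\gamma\in L^2_-$ and $v_\gamma\in L^2_+$. So the functions $\tr_\gamma$ span a dense subspace of $L^2_-$, and the functions $v_\gamma$ span a dense subspace of $L^2_+$.

Let $T$ be an intertwiner. It preserves $H_\emptyset=\C$, and hence the functions of mean zero. By Proposition~\ref{prop:scalar}, $\tr_{\gamma_1}$ and $v_{\gamma_1}$ are eigenvectors of $T$. As $\Mod(S)$ is transitive on nonseparating curves, $T$ is scalar on each of $L^2_-$ and $L^2_+$. The commutant of $\Mod(S)$ is therefore spanned by the projections onto the three summands, which proves the theorem.
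\end{proof}

\section{Proofs of Theorem~\ref{thm:subgroup} and Corollary~\ref{cor:joinings}}

High powers of a Dehn twist no longer have spectral gaps on the vectors used above. We use instead the vanishing of a spectral density at a single point.

\begin{proof}[Proof of Theorem~\ref{thm:subgroup}]
Let $C$ be a bounded operator on $L^2_+$ which commutes with the subgroup, and extend it by zero to $L^2(X)$. Let $\gamma$ and $\delta$ meet once, and let $m\geq1$ be such that $C$ commutes with $D_\delta^m$. Then $C=\sum_{\omega^m=1}C_\omega$, where
\[C_\omega=\frac1m\sum_{j=0}^{m-1}\omega^{-j}D_\delta^jCD_\delta^{-j},\qquad D_\delta C_\omega=\omega C_\omega D_\delta.\]
Each $C_\omega$ commutes with a nonzero power of every Dehn twist. By Proposition~\ref{prop:multi}, $C_\omega v_\gamma=F(y)$, where $y=\tr_\gamma$ and $F(y)$ is even with mean zero.

We use the coordinates of Subsection~\ref{ss:torus} on the torus filled by $\gamma$ and $\delta$. The joint density of $(\theta_c,\theta,t)$ is a bounded, continuous, positive function of $\theta_c$ on the region $0<\theta_c<2\min(\theta,\pi-\theta)$. For fixed $\theta$, we may replace $\theta_c$ by the variable $r=\beta\in(0,2)$. Let $F_k(r)$ be the $k$--th Fourier coefficient of $t\mapsto F(r\cos t)$. The spectral measure of $F(y)$ for $D_\delta$ is the sum, over $k$, of the images under $\theta\mapsto e^{ik\theta}$ of the measures $h_k(\theta)\,d\theta$ on $(0,\pi)$, where
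\[h_k(\theta)=\int_0^2|F_k(r)|^2\,w(\theta,r)\,dr\]
and $w$ is continuous and positive. By Fatou's lemma, $h_k$ is lower semicontinuous. So unless $F_k=0$, the function $h_k$ is bounded below by a positive constant near each point of $(0,\pi)$.

Let $J_\epsilon=\{e^{i\phi}:0<|\phi|<\epsilon\}$. The function $v_\gamma$ is bounded and has only the modes $0$ and $\pm2$. The set where $e^{2i\theta}\in J_\epsilon$ has measure $O(\epsilon^2)$, because on it $\theta_c<\epsilon$ and $\theta$ is within $\epsilon/2$ of $0$ or $\pi$. Hence
\[\|\one_{\omega J_\epsilon}(D_\delta)F(y)\|^2\leq\|C_\omega\|^2\,\|\one_{J_\epsilon}(D_\delta)v_\gamma\|^2=O(\epsilon^2).\]
On the other hand, if $k>0$, $F_k\neq0$ and $e^{ik\theta}=\omega$ has a solution in $(0,\pi)$, then the left side is at least a positive multiple of $\epsilon$. Such a solution exists for all $k\geq3$, and for $k=2$ when $\omega\neq1$. It follows that $C_\omega v_\gamma=0$ for $\omega\neq1$, and that $C_1v_\gamma=\lambda_\gamma v_\gamma$ for a scalar $\lambda_\gamma$.

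Therefore $Cv_\gamma=\lambda_\gamma v_\gamma$ and $CD_\delta v_\gamma=\lambda_\gamma D_\delta v_\gamma$. Every curve meeting $\gamma$ once has the form $D_\delta(\gamma)$ with $\delta$ meeting $\gamma$ once. Any two nonseparating curves are joined by a chain in which consecutive curves meet once~\cite{FM}. So $\lambda_\gamma$ does not depend on $\gamma$. The functions $v_\gamma$ span a dense subspace of $L^2_+$, and thus $C$ is scalar on $L^2_+$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:joinings}]
A measure $\nu$ as in the statement is determined by the contraction $M$ of $L^2(X)$ defined by
\[\langle Mf,h\rangle=\int f(\rho)\overline{h(\rho')}\,d\nu(\rho,\rho').\]
This operator commutes with $\Mod(S)$, fixes $1$ and preserves real functions. By Theorem~\ref{thm:main}, it acts on $L^2_+$ and $L^2_-$ by a pair of real scalars. For the three listed measures, these pairs are
\[(0,0),\qquad(1,1),\qquad\Big(1,\frac{-1}{4^g-1}\Big).\]
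These points are affinely independent, so $\nu$ is an affine combination of the three measures. The three measures are mutually singular, because $\mu$ has no atoms and $A$ acts freely almost everywhere. Hence the coefficients are nonnegative.

The $L^2$ space of a factor is an invariant subspace containing $\C$, so it is a sum of some of the three summands. It cannot be $\C\oplus L^2_-$, since this space contains $\tr_\gamma$ but not $\tr_\gamma^2$ for $\gamma$ nonseparating. The remaining possibilities correspond to a point, $X/A$ and $X$.
\end{proof}

\end{document}
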